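\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\pp}{\mathbb{P}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\dd}{\mathbb{D}}
\newcommand{\oo}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\bx}{\mathbf{x}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ob}{ob}

\newtheorem{introthm}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Global Deformations of Fano Complete Intersections]{Global Deformations of Fano Complete Intersections of Low Degree}
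\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study limits of complete intersections in smooth families of compact complex manifolds, with no K\"ahler assumption on the limit. We prove that in every dimension $n\geq 3$ a limit of smooth cubic hypersurfaces is a cubic hypersurface. We prove the same for intersections of two quadrics and for intersections of a quadric and a cubic. Each of these three families is therefore a full deformation class of compact complex manifolds. The proof places the limit in a formal degeneration of the ambient projective space and studies the limits of the translation vector fields.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A basic problem in deformation theory is to find all the complex manifolds that can be reached from a given one in a connected family. Small deformations are governed by cohomology. Limits are harder, because a limit of projective manifolds need not be K\"ahler, as Hironaka showed \cite{Hi62}. The limit of an ample line bundle may then have negative degree on some curves, and the usual tools of projective classification do not apply.

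The problem goes back to Kodaira and Spencer \cite{KS58}, who asked whether $\pp^n$ can degenerate smoothly to another manifold. Siu proved that it cannot \cite{Si89}, and Hwang did the same for quadrics of dimension at least three \cite{Hw95}. Hwang and Mok treated all irreducible compact Hermitian symmetric spaces under a K\"ahler assumption \cite{HM98}. These results lead to the following question, recorded in \cite[Question~1.3]{Do14}: is a smooth limit of Fano manifolds of Picard number one again a Fano manifold?

In dimension three more cases are known. Koll\'ar \cite[Section~5.3]{Ko91} and Nakamura studied Moishezon threefolds homeomorphic to $\pp^3$ or to a quadric, and Nakamura treated limits of cubic threefolds \cite{Na96}. Dorsch treated quartic double solids and intersections of two quadrics in $\pp^5$ \cite{Do14}. These are the works closest to ours. In this article we answer the question for three families of complete intersections, in every dimension $n\geq3$.

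\subsection{Limits of complete intersections}

By a \emph{family} we mean a proper holomorphic submersion of complex manifolds with connected fibers. We write $\dd$ for a disc with coordinate $t$.

\begin{introthm}\label{ithm:limit}
Let $n\geq 3$, and let $\mathbf d$ be one of the multidegrees $(2)$, $(3)$, $(2,2)$, $(2,3)$. Let $\pi\colon\cY\to\dd$ be a family such that $Y_t$ is isomorphic to a smooth $n$-dimensional complete intersection of multidegree $\mathbf d$ for every $t\neq0$. Then $Y_0$ is isomorphic to a smooth complete intersection of multidegree $\mathbf d$.
\end{introthm}

The case $\mathbf d=(2)$ is Hwang's theorem. We include it because the proof covers it at no cost. In the other cases the fibers are allowed to vary in moduli. When $Y_0$ is assumed to be projective, the statement follows from the classifications of Fujita \cite{Fu90} and Mukai \cite{Mu89}. The point of Theorem~\ref{ithm:limit} is that no such assumption is made.

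\begin{introthm}\label{ithm:class}
Let $n$ and $\mathbf d$ be as in Theorem~\ref{ithm:limit}. Suppose that one fiber of a family over a connected complex manifold is a smooth $n$-dimensional complete intersection of multidegree $\mathbf d$. Then so is every fiber.
\end{introthm}

For instance, every compact complex manifold that is deformation equivalent to a cubic fourfold is a cubic fourfold.

\subsection{The hypotheses}

The conclusion fails for surfaces, since the quadric $\pp^1\times\pp^1$ degenerates smoothly to the Hirzebruch surface $\mathbb F_2$. It also fails for quartic hypersurfaces, which degenerate smoothly to double covers of quadrics by a construction of Mori \cite{Mo75}. For projective limits of hypersurfaces of higher degree, see \cite{OS20}. Among complete intersections of Fano index at least $n-2$, the only multidegree for which we do not decide whether the conclusion holds is $(2,2,2)$. We do not address the question above for arbitrary Fano manifolds.

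\subsection{Limits of translations}

The affine cone over $Y_t$ lies in $\cc^{N+1}$, which carries the translation fields $\partial/\partial x_i$. We choose a limit $\cE$ of the ambient tangent bundle in which the tangent bundle of the cone remains a subbundle. We call $\cE$ a \emph{collar}. The fields $D_i=t^a\partial/\partial x_i$ are sections of $\cE$ for large $a$, and we take $a$ as small as possible. If $a=0$, then $Y_0$ is a complete intersection.

Suppose that $a\geq1$. We use the commutativity of the $D_i$ to integrate $\cE$ to a smooth formal neighborhood of $\cY$. A linearization argument in this neighborhood shows that no constant combination of the $D_i$ agrees with the Euler field at a point of the central fiber. On the other hand, the end point of a sufficiently general orbit contained in $Y_0$ would be such a point. In low degree this forces the $D_i$ to span a complement to the tangent bundle. We can then lower $a$, which is a contradiction.

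Limits of vector fields and their orbits were already used in \cite{Si89,Hw95}. The study of vector fields of negative degree goes back to Mori--Sumihiro \cite{MS78} and Wahl \cite{Wa83}. We change collars by elementary modifications along the central fiber, as in Langton's work \cite{La75}.

\subsection*{Organization of the paper}

Section~\ref{sec:prelim} describes the central fiber and its vector fields of negative degree. Collars are introduced in Section~\ref{sec:collars}. In Section~\ref{sec:formal} we construct the formal neighborhood, and in Section~\ref{sec:orbits} we study the orbits of the limit translations. Theorems~\ref{ithm:limit} and~\ref{ithm:class} are proved in Section~\ref{sec:proofs}.

\section{Preliminaries}\label{sec:prelim}

We fix a family as in Theorem~\ref{ithm:limit}, put $Y=Y_0$, and shrink $\dd$ when needed. We write $\mathbf d=(d)$ or $\mathbf d=(2,d)$ with $d\in\{2,3\}$. We set $\kappa=0$ in the first case and $\kappa=1$ in the second, and we put $N=n+1+\kappa$. A subscript $0$ on a sheaf, or a bar on a polynomial, denotes reduction modulo $t$.

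\subsection{The central fiber}

\begin{lemma}\label{lem:L}
There is a line bundle $L$ on $\cY$ which restricts to $\oo(1)$ on $Y_t$ for $t\neq0$. The manifold $Y$ is Moishezon, and $\Pic(Y)=\zz L$.
\end{lemma}

\begin{proof}
By the theorems of Ehresmann and Lefschetz, $H^2(\cY,\zz)\cong H^2(Y_t,\zz)$ is freely generated by the hyperplane class $\eta$. We have $c_1(\cY)=r\eta$ with $r=n+2-d-\kappa\geq1$. Hence $r\eta$ maps to zero in the vector space $H^2(\cY,\oo_{\cY})$, and so does $\eta$. This gives $L$.

By semicontinuity $L|_Y$ is big, so $Y$ is Moishezon. It therefore has a smooth projective modification \cite{Mo67}. Modifications of manifolds preserve $b_1$ and $H^1(\oo)$. Since $b_1(Y)=0$, we get $H^1(Y,\oo_Y)=0$. Thus $\Pic(Y)$ injects into $H^2(Y,\zz)=\zz\eta$.
\end{proof}

The sheaf $\pi_*L$ is free of rank $N+1$. We fix a basis $x=(x_0,\dots,x_N)$. The restrictions of the $x_i$ to $Y$ are linearly independent, and we denote their span by $V\subseteq H^0(Y,L)$. The \emph{degree} of a torsion-free sheaf on $Y$ is the integer $k$ such that its determinant is $L^k$. Every prime divisor has positive degree. Hence the divisor of a nonzero section of $L$ on $Y$ is prime.

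\begin{lemma}\label{lem:rank}
A nonzero element of the kernel of $\Sym^2H^0(Y,L)\to H^0(Y,L^2)$ has rank at least $5$.
\end{lemma}

\begin{proof}
An element of rank at most $4$ has the form $s_1s_2-s_3s_4$. Suppose that it vanishes on $Y$. If some $s_i$ is zero, then both products are zero. Otherwise $s_1,s_2$ have the same prime divisors as $s_3,s_4$, so $s_1s_2=s_3s_4$ already in $\Sym^2H^0(Y,L)$.
\end{proof}

Fix a smooth projective modification $\widetilde Y\to Y$. It is an isomorphism outside an analytic subset $\Sigma\subset Y$ of codimension at least two. A very ample linear system on $\widetilde Y$ induces a subsystem of $|L^j|$, for some $j>0$, which embeds $Y\setminus\Sigma$. Let $W\not\subset\Sigma$ be an irreducible reduced analytic subset of positive dimension. Then $L^j|_W$ has two independent sections. Therefore
\begin{equation}\label{eq:positive}
H^0(W,L^{-k})=0\ \text{ for all }k>0,\qquad\text{and}\qquad L\cdot W>0\ \text{ if }\dim W=1.
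\end{equation}

\subsection{Equations}

If $\kappa=1$, we choose a quadratic form $Q$ over $\cc\{t\}$ with $Q(x)=0$ and $\bar Q\neq0$. If $\kappa=0$, we put $Q=0$. We then choose a form $F$ of degree $d$ over $\cc\{t\}$ with $F(x)=0$ and
\begin{equation}\label{eq:primitive}
\bar F\notin(\bar Q).
\end{equation}
To find $F$, start with an equation which is not a multiple of $Q$, and repeatedly subtract a multiple of $Q$ and divide by $t$. The process stops, because the forms of degree $d$ modulo $Q$ constitute a free $\cc\{t\}$-module of finite rank. For $t\neq0$ the sections $x_i$ embed $Y_t$ in $\pp^N$ with ideal $(Q,F)$.

Suppose that $\kappa=1$. By Lemma~\ref{lem:rank}, the form $\bar Q$ has rank at least $5$. So it is irreducible, and the sections $\partial_i\bar Q(x)\in V$ have no common divisor. We enlarge $\Sigma$ so that it contains their common zeros. For both values of $\kappa$ we also add the base locus of $V$ to $\Sigma$. The codimension of $\Sigma$ is still at least two.

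\subsection{Vector fields of negative degree}

Let $C\to\cY$ be the complement of the zero section in $L^{-1}$, and let $C_W$ be its restriction to a subset $W$. Sections of $L^k$ are the functions on $C$ which are homogeneous of degree $k$. We denote the Euler field of $C$ by $\varepsilon$.

Let $T$ be the sheaf on $\cY$ of vector fields on $C$ which annihilate $t$ and lower degrees by one. It is locally free of rank $n+1$. Sections of $T\otimes L^{1-m}$ are vector fields of degree $-m$. We use the same notation for a sheaf on $\cY$ and for its pullback to $C$. On $C$, the bundle $L$ is trivial and $T$ is the relative tangent bundle.

\begin{lemma}\label{lem:orbit}
Let $W\subseteq Y$ be an irreducible reduced analytic subset of positive dimension with $W\not\subset\Sigma$. Let $\theta\in H^0(W,T\otimes L^{1-m})$ be nonzero and tangent to $C_W$, where $m\geq1$. Then $m=1$, and $\theta=\varepsilon$ at some point of $C_W$.
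\end{lemma}

\begin{proof}
Take local coordinates $z$ on $Y$ and a local generator $\lambda$ of $L$. Write
\[
\theta(z)=\lambda^{-m}\alpha(z),\qquad \theta(\lambda)=\lambda^{1-m}\beta(z),
\]
with $\alpha$ and $\beta$ holomorphic on $W$. If $\alpha$ vanished identically, then $\theta$ would give a nonzero section of $L^{-m}|_W$, against \eqref{eq:positive}. So we may choose a trajectory $\gamma(\tau)$ of $\theta$ starting over a point of $W\setminus\Sigma$ at which $\alpha\neq0$.

The derivation $\theta$ lowers degrees in $\bigoplus_kH^0(W,L^k)$, and this ring has no elements of negative degree. Hence $f(\gamma(\tau))$ is a polynomial in $\tau$ for every section $f$ of a power of $L$. Apply this to the sections which embed $\widetilde Y$. It follows that the projection of $\gamma$ to $Y$ extends to a nonconstant holomorphic map $\nu\colon\pp^1\to W$. Apply it also to a section in $V$ which is nonzero at the starting point. It follows that $\gamma$ extends to a meromorphic section of $\nu^*L^{-1}$. This bundle has negative degree by \eqref{eq:positive}, so $\gamma$ has a pole.

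In coordinates near the image of the pole we have, by analytic continuation,
\[
\frac{dz}{d\tau}=\lambda^{-m}\alpha(z),\qquad \frac{d(\lambda^m)}{d\tau}=m\beta(z).
\]
The right side of the second equation is holomorphic there. So the pole is at $\tau=\infty$, the function $\lambda^m$ has a simple pole, and $\beta(\nu(\infty))\neq0$. Thus $m=1$. Since $dz/d\tau=O(\tau^{-2})$, the first equation gives $\alpha(\nu(\infty))=0$. Over $\nu(\infty)$ we therefore have $\theta=\beta\,\partial/\partial\lambda$. This equals $\varepsilon=\lambda\,\partial/\partial\lambda$ at the point $\lambda=\beta$.
\end{proof}

\begin{corollary}\label{cor:vanishing}
Let $G\subset Y$ be a prime divisor. If $m>\deg G$, then $H^0(G,T\otimes L^{1-m})=0$.
\end{corollary}

\begin{proof}
Let $\theta$ be a section, and let $g$ be an equation of $G$. Then $\theta(g)$ is a section of $L^{\deg G-m}|_G$, so it vanishes by \eqref{eq:positive}. Hence $\theta$ is tangent to $C_G$. Since $m\geq2$, Lemma~\ref{lem:orbit} gives $\theta=0$.
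\end{proof}

\section{Collars}\label{sec:collars}

From now on, sheaves on $\cY$ and on $C$ are considered as germs along the central fiber. The sections $x_i$ define a map $C\to\cc^{N+1}$. Its differential embeds $T$ in $\oo^{N+1}$, and we have an exact sequence
\begin{equation}\label{eq:normal}
0\to T[1/t]\to\oo[1/t]^{N+1}\xrightarrow{\ (dQ,\,dF)\ }\bigl(L^{\oplus\kappa}\oplus L^{d-1}\bigr)[1/t]\to0.
\end{equation}

\begin{definition}
A \emph{collar} is an $\oo$-submodule $\cE\subset\oo[1/t]^{N+1}$ on $\cY$ such that, for some integers $p$ and $c$,
\[
dQ(\cE)=t^pL^{\oplus\kappa},\qquad dF(\cE\cap\ker dQ)=t^cL^{d-1},\qquad \cE\cap\ker dQ\cap\ker dF=T.
\]
It has \emph{depth at most} $a$ if it contains $t^a\oo^{N+1}$.
\end{definition}

A collar is locally free and contains $T$ as a subbundle. The quotient $\cN=\cE/T$ sits in an exact sequence
\begin{equation}\label{eq:N}
0\to M\to\cN\to L^{\oplus\kappa}\to0,\qquad M\cong L^{d-1},
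\end{equation}
which need not split.

Collars exist. Indeed, choose splittings of \eqref{eq:normal} on a finite cover of $Y$. They differ by maps to $T[1/t]$. For large $c$, the sums of $T$ with the images of $t^c(L^{\oplus\kappa}\oplus L^{d-1})$ therefore glue to a collar. Every collar has finite depth, since $Y$ is compact. We let $a\geq0$ be the least integer for which there is a collar of depth at most $a$.

\begin{proposition}\label{prop:depthzero}
If $a=0$, then $Y$ is a complete intersection of multidegree $\mathbf d$.
\end{proposition}

\begin{proof}
We have $T\subset\oo^{N+1}\subset\cE$, and $T$ is a subbundle of $\cE$. So $T$ is a subbundle of $\oo^{N+1}$. This means that $V$ has no base points and defines an unramified morphism $Y\to\pp^N$. In particular $Y$ is projective. Since $2n>N$, the morphism is a closed embedding by the theorem of Fulton and Hansen \cite{FH79}. Its image has degree $L^n=2^\kappa d$. It lies in the scheme $\{\bar Q=\bar F=0\}$, which by \eqref{eq:primitive} is a complete intersection of the same dimension and degree. Hence the two agree.
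\end{proof}

\emph{Until the end of the proof of Theorem~\ref{ithm:limit}, we assume that $a\geq1$.} We put
\[
D_i=t^a\frac{\partial}{\partial x_i},\qquad D_v=\sum_iv_iD_i\quad(v\in\cc^{N+1}).
\]

\begin{lemma}\label{lem:normalize}
There is a collar of depth at most $a$ with $p=a$ and $c\geq a$, such that the $D_i$ generate $\cN_0$ at a general point of $Y$.
\end{lemma}

\begin{proof}
Start with any collar of depth at most $a$. If $\kappa=1$, then $p\leq a$, because $d\bar Q$ does not vanish identically on $Y$. We replace $\cE$ by $\cE\cap dQ^{-1}(t^aL)$ and obtain $p=a$. If $\kappa=0$, the value of $p$ plays no role.

Among these collars the integer $c$ is bounded above. Indeed, $t^{c-a}$ divides the sections $\partial_iF$ if $\kappa=0$, and the sections $\partial_iQ\,\partial_jF-\partial_jQ\,\partial_iF$ if $\kappa=1$. We take $c$ maximal.

Let $\cN'\subseteq\cN_0$ be the subsheaf generated by the $D_i$. It maps onto $L^{\oplus\kappa}$ outside $\Sigma$. Suppose that its rank is $\kappa$. Then it defines a splitting of \eqref{eq:N} on $Y\setminus\Sigma$, which extends to $Y$ by Hartogs' theorem. The preimage in $\cE$ of the resulting complement to $M_0$ is a collar. It contains the $D_i$ and has invariants $p$ and $c+1$. This is a contradiction, so $\cN'$ has rank $\kappa+1$.

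Finally, outside $\Sigma$ the bundle $\oo^{N+1}\cap\ker dQ$ reduces to the kernel of $d\bar Q$. If $c<a$, then $t^a(\oo^{N+1}\cap\ker dQ)$ maps to zero in $M_0$, and $\cN'$ would have rank $\kappa$. So $c\geq a$.
\end{proof}

We fix such a collar. Let $\cG'\subseteq\cE_0$ be the subsheaf generated by the $D_i$, so that $\cN'$ is the image of $\cG'$.

\begin{lemma}\label{lem:degree}
Every nonzero torsion-free quotient of $\cG'$ has positive degree. Moreover, there is a nonzero $h\in H^0(Y,L^e)$ with $0\leq e\leq d-1$ such that, outside a subset of codimension two,
\begin{equation}\label{eq:h}
\cN'+M_0=\cN_0\qquad\text{and}\qquad\cN'\cap M_0=hM_0.
\end{equation}
\end{lemma}

\begin{proof}
We have $\sum x_iD_i=t^a\varepsilon$, and $\varepsilon$ is a section of $T\otimes L$. Hence $\sum x_iD_i=0$ in $\cE_0\otimes L$. A torsion-free quotient of $\cG'$ is globally generated, so it has nonnegative degree. Suppose that the degree is zero. Then some of the $D_i$ form a basis outside a subset of codimension two, and the others are constant combinations of them. The relation $\sum x_iD_i=0$ now gives a linear relation among the $x_i$ on $Y$, which is impossible.

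The first equality in \eqref{eq:h} holds outside $\Sigma$. The second defines $h$, since $\cN'\cap M_0$ is a nonzero subsheaf of a line bundle. We get $1\leq\deg\cN'=\kappa+d-1-e$, so $e\leq d-1$.
\end{proof}

\section{The formal neighborhood}\label{sec:formal}

In this section we show that the collar is the tangent bundle, along $C$, of a smooth formal neighborhood. We describe functions on this neighborhood by their Taylor series at the points $x+t^au$, where $u=(u_0,\dots,u_N)$.

\subsection{Jets}

We work on $C$. A \emph{$j$-jet} is an element $\varphi\in\oo[1/t][u]/(u)^{j+1}$ such that
\begin{equation}\label{eq:contact}
\xi(\varphi)\equiv\sum_it^{-a}\xi(x_i)\,\frac{\partial\varphi}{\partial u_i}\pmod{(u)^j}
\end{equation}
for every local section $\xi$ of $T$. Here $\xi$ acts on the coefficients of $\varphi$. A jet is \emph{integral} if its coefficients lie in $\oo$. We denote by $\cA_j\subset\cB_j$ the sheaves of integral $j$-jets and of all $j$-jets.

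These are sheaves of rings. Substituting integral jets into a holomorphic function gives an integral jet. The field $D_i$ acts by $\partial/\partial u_i$ and maps $\cA_j$ to $\cA_{j-1}$. The elements
\[
\bx_i=x_i+t^au_i
\]
are integral jets of every order, and $D_i\bx_k=t^a\delta_{ik}$. We use three further facts.

\begin{enumerate}
\item[(a)] The kernel of $\cB_j\to\cB_{j-1}$ is $\Sym^j\cN^\vee[1/t]$, where a form is identified with the polynomial obtained by evaluating it on $\sum u_iD_i$. This is immediate from \eqref{eq:contact}. The kernel of $\cA_j\to\cA_{j-1}$ is $\Sym^j\cN^\vee$. Indeed, the $D_i$ generate $\cN$ at a general point of the central fiber, so they detect poles along $t=0$.

\item[(b)] The map $\cB_j\to\cB_{j-1}$ is surjective. To see this, choose a local basis $\nu_\alpha$ of a complement to $T[1/t]$ in $\oo[1/t]^{N+1}$. The substitution $x+\sum s_\alpha\nu_\alpha$ has invertible Jacobian over $\oo[1/t][[s]]$. So the $D_i$ act as commuting derivations on this ring. The Taylor series $\sum_I(D^If)|_{s=0}\,u^I/I!$ of an element $f$ is a jet of every order. By (a) and induction, every jet arises in this way.

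\item[(c)] The linear part of $\varphi\in\cA_j$, for $j\geq1$, defines a section $\delta\varphi$ of $\cE^\vee$ with $\delta\varphi(D_i)=(D_i\varphi)|_{u=0}$. On $T$ it is the differential of the constant term of $\varphi$. Conversely, every lift of the differential of a function to $\cE^\vee$ defines an integral $1$-jet.
\end{enumerate}

A \emph{coordinate system} of order $j\geq1$ is a list $z_0,\dots,z_N$ of integral $j$-jets with the following properties. The constant terms of $z_0,\dots,z_n$, together with $t$, are local coordinates on $C$. The constant terms of the other $z_k$ vanish. The $\delta z_k$ form a basis of $\cE^\vee$. Coordinate systems of order one exist by (c). By (a), every integral $j$-jet is a holomorphic function of $t$ and of a coordinate system of order $j$.

\begin{proposition}\label{prop:extend}
The map $\cA_j\to\cA_{j-1}$ is surjective for every $j\geq1$.
\end{proposition}

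\begin{proof}
For $j=1$ this follows from (c). Let $j\geq2$, and assume the statement for smaller orders. In particular, there are coordinate systems of order $j-1$.

\medskip
\emph{Step 1: the obstruction.}
Let $P$ be the free $\oo$-module of forms of degree $j$ in $u$, and let $S=\Sym^j\cN^\vee\subset P$. By (a), the quotient $P/S$ has no $t$-torsion. Given $\varphi\in\cA_{j-1}$, extend it to $\cB_j$ by (b). The part of degree $j$ of the extension has a well-defined class
\[
\ob(\varphi)\in\mathcal Q:=P[1/t]\big/\bigl(P+S[1/t]\bigr).
\]
It vanishes exactly when $\varphi$ extends to $\cA_j$. If $\varphi=f(t,z)$ in a coordinate system, then
\[
\ob(\varphi)=\sum_k\frac{\partial f}{\partial z_k}\ob(z_k),\qquad \delta\varphi=\sum_k\frac{\partial f}{\partial z_k}\delta z_k.
\]
So $\ob(\varphi)$ depends only on $\delta\varphi$, and linearly so. The construction is compatible with scaling. A jet of degree one has coefficients of degree $1-j$ in order $j$. We thus obtain a homomorphism $\cE^\vee\to\mathcal Q\otimes L^{1-j}$ on $\cY$.

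Suppose that it is nonzero. It is killed by a power of $t$, since $Y$ is compact. Choose $k\geq0$ such that $t^k\ob\neq0$ and $t^{k+1}\ob=0$. Multiplication by $t$ identifies the kernel of $t$ on $\mathcal Q$ with $P_0/S_0$. Hence $t^k\ob$ is a nonzero homomorphism
\[
\omega\colon\cE_0^\vee\to(P_0/S_0)\otimes L^{1-j}.
\]

\emph{Step 2: the values of $\omega$.}
Let $\varphi\in\cA_{j-1}$. The jet $t^k\varphi$ has an extension whose part of degree $j$ is $t^{-1}\psi$, with $\psi\in P$. Its reduction $\bar\psi$ represents $\omega(\delta\varphi)$. By induction, $D_i(t^k\varphi)\in\cA_{j-2}$ extends to $\cA_{j-1}$. Comparing the two extensions by (a), we find
\[
\partial\bar\psi/\partial u_i\in\Sym^{j-1}\cN_0^\vee\qquad\text{for all }i.
\]
We regard $\bar\psi$ as a symmetric $j$-linear form on $\oo_Y^{N+1}$. Since $j\geq2$, it vanishes whenever one argument lies in the kernel of $\oo_Y^{N+1}\to\cN_0$. So $\bar\psi$ is a meromorphic section of $\Sym^j\cN_0^\vee$. It is holomorphic whenever one argument lies in $\cN'$.

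By \eqref{eq:h} and Hartogs' theorem, $h\,\bar\psi|_{M_0^{\otimes j}}$ is holomorphic. For the same reason, it is divisible by $h$ exactly when $\bar\psi\in S_0$. Let $Z\subset Y$ be the subspace defined by $h$. Then $\omega$ gives a nonzero section of
\[
\bigl(\cE_0\otimes L^{1-j}\otimes M_0^{-j}\otimes L^e\bigr)\big|_Z\cong\bigl(\cE_0\otimes L^{1-jd+e}\bigr)\big|_Z.
\]

\emph{Step 3: vanishing.}
The sheaf $\oo_Z$ has a filtration with quotients $L^{-l}|_G$, where $l\geq0$ and $G$ is a prime component of $Z$. We obtain a nonzero section of $(\cE_0\otimes L^{1-m})|_G$, where
\[
m\geq2d-e\geq d+1\qquad\text{and}\qquad\deg G\leq e\leq d-1.
\]
Its image in $(\cN_0\otimes L^{1-m})|_G$ vanishes by \eqref{eq:N} and \eqref{eq:positive}. So it is a section of $(T\otimes L^{1-m})|_G$. This contradicts Corollary~\ref{cor:vanishing}.
\end{proof}

Let $K\subset C_Y$ be a small closed coordinate polydisc, and put $\cA=\varprojlim\cA_j(K)$. By Proposition~\ref{prop:extend} and Cartan's Theorem~B, a coordinate system of order one near $K$ extends to all orders. Hence
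\begin{equation}\label{eq:A}
\cA\cong\oo(K)[[z_{n+1},\dots,z_N]],
\end{equation}
where $\oo(K)$ is the ring of germs along $K$ of holomorphic functions on $C$. The $D_i$ are commuting derivations of $\cA$. So is the ambient Euler field
\[
E=t^{-a}\sum_i\bx_iD_i.
\]
Indeed, by \eqref{eq:contact} it acts as $\varepsilon+\sum u_i\,\partial/\partial u_i$, which preserves integral jets. We have $E\bx_i=\bx_i$.

\subsection{Translations are not radial}

\begin{proposition}\label{prop:radial}
For every $v\in\cc^{N+1}$ and every $b\in C_Y$, we have $D_v(b)\neq\varepsilon(b)$ in the fiber of $\cE$ at $b$.
\end{proposition}

\begin{proof}
Suppose that equality holds. Complete \eqref{eq:A} at $b$ to obtain the ring $R=\cc[[t,z_0,\dots,z_N]]$. The derivations $D_i$ and $E$ extend to $R$. By assumption $\Theta=E-D_v$ maps $R$ into its maximal ideal $\mathfrak m$. The elements $f_i=\bx_i-t^av_i$ satisfy
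\[
\Theta t=0,\qquad\Theta f_i=f_i,\qquad D_if_k=t^a\delta_{ik}.
\]

The semisimple parts of $\Theta$ on the quotients $R/\mathfrak m^l$ are compatible derivations. They define a derivation $\Theta_s$ of $R$, and again $\Theta_st=0$ and $\Theta_sf_i=f_i$. After a change of coordinates fixing $t$, we may assume that $\Theta_sz_k=e_kz_k$ with $e_k\in\cc$. Then $f_i$ involves only monomials of weight one.

Let $A\in\operatorname{Mat}_{N+1}(\cc[[t]])$ be the matrix $(\partial f_i/\partial z_k)$ at $z=0$. The relations $D_if_k=t^a\delta_{ik}$ show that $\det A\neq0$. If some $e_k$ were different from $1$, the corresponding column of $A$ would vanish. So all $e_k$ equal $1$, and therefore $f=Az$.

Modulo $t$, the $f_i$ restrict to the linearly independent functions $x_i$ on the germ of $C_Y$ at $b$. Hence $A$ is invertible over $\cc[[t]]$. It follows that every $D_iz_k$ is divisible by $t^a$. Thus $D_v(b)=0$, while $\varepsilon(b)\neq0$. This is a contradiction.
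\end{proof}

\section{Orbits of the limit translations}\label{sec:orbits}

We now choose the normal coordinates in \eqref{eq:A}. Put
\[
w=t^{-a}Q(\bx)\in\cA.
\]
If $\kappa=1$, then $\delta w$ is the projection $\cE\to L$, because $p=a$. So we may take $z_N=w$. If $\kappa=0$, then $w=0$. In both cases we write $s=z_{n+1}$. The ideal of $C$ in $\cA$ is $(w,s)$.

Let $y\in K$ be a point lying over $Y\setminus\Sigma$. Choose a local section $\sigma$ of $C\to\dd$ through $y$. Evaluating coefficients along $\sigma$ gives a homomorphism
\[
\cA\to\cc[[t,u]],\qquad\varphi\mapsto\varphi^\sigma.
\]
We write $\varphi^y\in\cc[[u]]$ for the reduction of $\varphi^\sigma$ modulo $t$. It is the restriction of $\varphi$ to the formal orbit of $y$ under the $D_i$. We have $w^y=\ell$, where $\ell(u)$ is the differential of $\bar Q$ at $x(y)$. We put $H=\{\ell=0\}\subseteq\cc^{N+1}$. It is a hyperplane if $\kappa=1$, and the whole space if $\kappa=0$.

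\subsection{Orbits contained in the central fiber}

\begin{proposition}\label{prop:nolines}
Let $v\in H$, and suppose that $s^y$ vanishes on the line $\cc v$. Then $D_v(y)=0$.
\end{proposition}

\begin{proof}
The homomorphism $\varphi\mapsto\varphi^y(\tau v)$ kills $t$, $w$ and $s$. So it defines a formal arc $\gamma$ in $C_Y$. It intertwines $D_v$ with $d/d\tau$. Hence the coordinates $z_0,\dots,z_n$ of $\gamma$ solve a holomorphic differential equation, and $\gamma$ converges. The functions $D_vw$ and $D_vs$ vanish along $\gamma$. So $D_v$ lies in $T$ along $\gamma$, and $\gamma$ is a trajectory of $D_v$.

Suppose that $D_v(y)\neq0$. Let $W$ be the smallest analytic subset of $Y$ containing the projection of $\gamma$. It is irreducible, and $W\not\subset\Sigma$. If $W$ is a point, then $D_v(y)$ is a nonzero multiple of $\varepsilon(y)$. By homogeneity, $D_v=\varepsilon$ at some point of the same fiber of $C$.

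Assume now that $\dim W>0$. The image of $D_v$ in $\cN_0$ vanishes along $\gamma$, hence on $W$. So $D_v|_W$ is a section of $T|_W$. Applying it to local equations of $W$ gives an $\oo_W$-linear map $I_W/I_W^2\to L^{-1}|_W$. This map also vanishes along $\gamma$, hence on $W$. Thus $D_v$ is tangent to $C_W$. By Lemma~\ref{lem:orbit}, it equals $\varepsilon$ at some point of $C_W$.

Both conclusions contradict Proposition~\ref{prop:radial}.
\end{proof}

\subsection{The equation on an orbit}

Write $dQ_\sigma$ and $dF_\sigma$ for the differentials at $x(\sigma)$, which are linear forms over $\cc\{t\}$. By the definition of $c$, the form $dF_\sigma$ is divisible by $t^{c-a}$ on the kernel of $dQ_\sigma$. Hence
\[
dF_\sigma=\mu\,dQ_\sigma+t^{c-a}J,
\]
with $\mu\in\cc\{t\}$ and $J$ a linear form. We take $\mu=0$ if $\kappa=0$. For $v\in H$, the image of $D_v(y)$ in $\cN$ lies in $M$, and it is given by $\bar J(v)$. So the linear part of $s^y|_H$ is a nonzero constant times $\bar J|_H$. By Lemma~\ref{lem:normalize}, it is nonzero for general $y$.

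The integral jet $t^{-a}F(\bx)$ has zero constant term. So we can write
\[
t^{-a}F(\bx)=sU\qquad\text{in }\cA/(w).
\]
Let $F_2(u)$ be the quadratic term of the Taylor expansion of $F$ at $x(\sigma)$, and put $B=F_2-\mu Q$. Evaluating along $\sigma$ and subtracting $\mu w^\sigma$, we get
\begin{equation}\label{eq:taylor}
s^\sigma U^\sigma\equiv t^{c-a}J+t^aB\pmod{t^{2a}}
\end{equation}
in the regular local ring $\cc[[t,u]]/(w^\sigma)$. The reduction of this ring modulo $t$ is the ring of formal functions on $H$.

\begin{lemma}\label{lem:B}
Suppose that $c>a$. Then $d=3$, and $\bar B|_H$ has rank at least $3$ for general $y$.
\end{lemma}

\begin{proof}
Since $c>a$, the gradient of $\bar F$ is proportional to that of $\bar Q$ along $Y\setminus\Sigma$. By Hartogs' theorem there is $g\in H^0(Y,L^{d-2})$ with
\begin{equation}\label{eq:gradient}
\partial_i\bar F(x)=g\,\partial_i\bar Q(x)\qquad\text{on }Y,\ \text{ for all }i.
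\end{equation}
We take $g=0$ if $\kappa=0$. We have $\mu(0)=g(y)$. If $d=2$, then $g$ is constant and \eqref{eq:gradient} is a linear relation among the $x_i$. So $\bar F=g\bar Q$, against \eqref{eq:primitive}. Hence $d=3$.

Put $q=x(y)\in\cc^{N+1}$ and $\partial_q=\sum q_i\partial_i$. Then
\[
\ell=\partial_q\bar Q,\qquad\bar B=\partial_q\bar F-g(y)\bar Q.
\]
By \eqref{eq:gradient}, we have $\bar B(x)=g\,\ell(x)$ on $Y$. Suppose that $\bar B|_H$ has rank at most $2$. Write $\bar B=B'+\ell m$, with $B'$ of rank at most $2$ and $m$ linear. We identify linear forms with elements of $V$. Then
\[
\bar B-g\ell=B'+\ell(m-g)\in\Sym^2H^0(Y,L)
\]
has rank at most $4$ and vanishes on $Y$. By Lemma~\ref{lem:rank}, it is zero. In particular $g\in V$, so $g$ is a linear form. The identity $\bar B=g\ell$ then reads
\[
\partial_q(\bar F-g\bar Q)=0.
\]
By \eqref{eq:primitive}, this confines $q$ to a proper linear subspace of $\cc^{N+1}$. The $x_i$ are linearly independent on $Y$, so this fails for general $y$.
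\end{proof}

\begin{lemma}\label{lem:c}
We have $c<2a$.
\end{lemma}

\begin{proof}
Suppose that $c\geq2a$, and take $y$ general. Then $s^y|_H$ has a nonzero linear part, and $\bar B|_H$ is irreducible by Lemma~\ref{lem:B}. If $c>2a$, then \eqref{eq:taylor} shows that $s^y|_H$ divides $\bar B|_H$. Taking lowest order terms gives a linear factor of $\bar B|_H$, which is impossible.

So $c=2a$. Then \eqref{eq:taylor} shows that $s^y|_H$ is a unit times $(\bar J+\bar B)|_H$. The cone $\{\bar J=\bar B=0\}$ has codimension at most two in $H$, while the radical of $\bar B|_H$ has codimension at least three. Choose $v$ in the cone but not in the radical. By Proposition~\ref{prop:nolines}, we have $D_v(y)=0$.

The $D_i$ commute. Hence $D^ID_vs=D_vD^Is$ vanishes at $y$ for every multi-index $I$. This means that $\partial_vs^y=0$. So $\bar J+\bar B$ divides $\partial_v(\bar J+\bar B)=\partial_v\bar B$ in the ring of formal functions on $H$. The nonzero linear form $\partial_v\bar B|_H$ therefore vanishes on an open subset of the quadric $\{\bar J+\bar B=0\}\subset H$. This is absurd, because the quadric is irreducible.
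\end{proof}

\subsection{Transversality}

\begin{proposition}\label{prop:transverse}
Let $y\in Y\setminus\Sigma$ and $v\in\cc^{N+1}$. If $D_v(y)$ lies in the fiber of $T$ at $y$, then $D_v(y)=0$.
\end{proposition}

\begin{proof}
We lift $y$ to a point of a polydisc $K$ lying over $Y\setminus\Sigma$. We first claim that $U$ is $t^{c-a}$ times a unit of $\cA/(w)\cong\oo(K)[[s]]$.

Write $U=t^kU'$, where $U'$ is not divisible by $t$. Modulo $t$ we have $U'=s^lU''$, with $U''$ not identically zero on $C_Y$. At a general point $y'\in K$, the series $s^{y'}|_H$ and $(U')^{y'}|_H$ are therefore nonzero. So the left side of \eqref{eq:taylor} at $y'$ has order exactly $k$ in $t$. By Lemma~\ref{lem:c}, the right side has order exactly $c-a$. Thus $k=c-a$. Now compare the linear parts of $t^{-a}F(\bx)=t^{c-a}sU'$ on $\cE\cap\ker dQ$. Since $dF$ maps this module onto $t^cL^{d-1}$, the constant term of $U'$ vanishes nowhere. This proves the claim.

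At the given point $y$, the claim, \eqref{eq:taylor} and Lemma~\ref{lem:c} show that $s^y|_H$ is a unit times $\bar J|_H$. If $D_v(y)$ lies in $T$, then $v\in H$ and $\bar J(v)=0$. So $s^y$ vanishes on $\cc v$, and Proposition~\ref{prop:nolines} applies.
\end{proof}

\section{Proofs of the main theorems}\label{sec:proofs}

Let $\cG\subseteq\cE_0$ be the saturation of $\cG'$. It is a reflexive sheaf.

\begin{proposition}\label{prop:split}
The map $\cG\to\cN_0$ is an isomorphism.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:normalize} and Proposition~\ref{prop:transverse}, it is an isomorphism at a general point. Hence it is injective. The composite $\cG\to L^{\oplus\kappa}$ is surjective outside $\Sigma$. Its kernel $\cG_1$ is a saturated subsheaf of $\cE_0$ of rank one. So $\cG_1\cong L^k$, with
\[
k+\kappa=\deg\cG\geq\deg\cG'\geq1
\]
by Lemma~\ref{lem:degree}.

We claim that $k\geq1$. Otherwise $\kappa=1$ and $\deg\cG=\deg\cG'=1$. Then $\cG=\cG'$ outside a subset of codimension two. Since $\deg\cN_0=d\geq2$, the map $\cG\to\cN_0$ drops rank along a divisor. Let $y$ be a general point of this divisor. There $\cG$ is a subbundle of $\cE_0$ generated by the $D_i$. So some $D_v(y)$ is nonzero and lies in $T$. This contradicts Proposition~\ref{prop:transverse}.

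The inclusion $\cG_1\to M_0$ is given by a nonzero section $g$ of $L^{d-1-k}$. Suppose that $g$ is not constant. Then $d=3$ and $k=1$, and $G=\{g=0\}$ is a prime divisor of degree one. Along $G$ the map $\cG_1\to\cE_0$ takes values in $T$. It is nonzero there, because $\cG_1$ is saturated. This gives a nonzero section of $(T\otimes L^{-1})|_G$, against Corollary~\ref{cor:vanishing}.

So $\cG_1\cong M_0$, and $\cG\to\cN_0$ is an isomorphism outside $\Sigma$. Both sheaves are reflexive, so it is an isomorphism everywhere.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ithm:limit}]
By Proposition~\ref{prop:depthzero}, it suffices to rule out $a\geq1$. In that case Proposition~\ref{prop:split} gives $\cE_0=T_0\oplus\cG$, and every $D_i$ reduces to a section of $\cG$. Let $\cE^\circ\subset\cE$ be the preimage of $\cG$. It maps onto $\cN$, and $\cE^\circ\cap T=tT$. Hence $t^{-1}\cE^\circ$ is a collar, with invariants $p-1$ and $c-1$. It contains every $t^{-1}D_i$, so its depth is at most $a-1$. This contradicts the choice of $a$.
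\end{proof}

\begin{proof}[Proof of Theorem~\ref{ithm:class}]
Any two points of the base are joined by a finite chain of holomorphic discs. So we may consider a family $\cY\to\dd$ with one fiber $Y_{t_0}$ of the given type. As in Lemma~\ref{lem:L}, the bundle $\oo(1)$ extends to a line bundle $L$ on $\cY$.

We have $H^1(Y_{t_0},L^k)=0$ for all $k$, and $Y_{t_0}$ is projectively normal. Since $\dd$ is Stein, Grauert's base change theorem shows that the coordinates of $Y_{t_0}$ extend to sections $x_0,\dots,x_N$ of $L$. It also shows that its equations extend to relations among the $x_i$ with holomorphic coefficients.

Consider the points of $\cY$ at which the $x_i$ fail to define an immersion of the fiber, or at which the differentials of these equations are dependent. They form an analytic subset disjoint from $Y_{t_0}$. Its image $\Lambda\subset\dd$ is therefore discrete. For $t\notin\Lambda$, the fiber $Y_t$ is an unramified cover of a smooth connected component of the zero scheme of the equations. That scheme is connected, so it is a smooth complete intersection. It is simply connected, so it is isomorphic to $Y_t$. For $t\in\Lambda$ we apply Theorem~\ref{ithm:limit}.
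\end{proof}

\begin{thebibliography}{99}

\bibitem{Do14} T.~Dorsch, \emph{On global deformations of quartic double solids}, arXiv:1402.5740.

\bibitem{Fu90} T.~Fujita, \emph{Classification theories of polarized varieties}, London Math. Soc. Lecture Note Ser. 155, Cambridge University Press, 1990.

\bibitem{FH79} W.~Fulton and J.~Hansen, \emph{A connectedness theorem for projective varieties, with applications to intersections and singularities of mappings}, Ann. of Math. (2) \textbf{110} (1979), 159--166.

\bibitem{Hi62} H.~Hironaka, \emph{An example of a non-K\"ahlerian complex-analytic deformation of K\"ahlerian complex structures}, Ann. of Math. (2) \textbf{75} (1962), 190--208.

\bibitem{Hw95} J.-M.~Hwang, \emph{Nondeformability of the complex hyperquadric}, Invent. Math. \textbf{120} (1995), 317--338.

\bibitem{HM98} J.-M.~Hwang and N.~Mok, \emph{Rigidity of irreducible Hermitian symmetric spaces of the compact type under K\"ahler deformation}, Invent. Math. \textbf{131} (1998), 393--418.

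\bibitem{KS58} K.~Kodaira and D.~C.~Spencer, \emph{On deformations of complex analytic structures, I, II}, Ann. of Math. (2) \textbf{67} (1958), 328--466.

\bibitem{Ko91} J.~Koll\'ar, \emph{Flips, flops, minimal models, etc.}, Surveys in Differential Geometry \textbf{1} (1991), 113--199.

\bibitem{La75} S.~G.~Langton, \emph{Valuative criteria for families of vector bundles on algebraic varieties}, Ann. of Math. (2) \textbf{101} (1975), 88--110.

\bibitem{Mo67} B.~G.~Moishezon, \emph{On $n$-dimensional compact varieties with $n$ algebraically independent meromorphic functions}, Amer. Math. Soc. Transl. (2) \textbf{63} (1967), 51--177.

\bibitem{Mo75} S.~Mori, \emph{On a generalization of complete intersections}, J. Math. Kyoto Univ. \textbf{15} (1975), 619--646.

\bibitem{MS78} S.~Mori and H.~Sumihiro, \emph{On Hartshorne's conjecture}, J. Math. Kyoto Univ. \textbf{18} (1978), 523--533.

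\bibitem{Mu89} S.~Mukai, \emph{Biregular classification of Fano 3-folds and Fano manifolds of coindex 3}, Proc. Nat. Acad. Sci. U.S.A. \textbf{86} (1989), 3000--3002.

\bibitem{Na96} I.~Nakamura, \emph{Moishezon threefolds homeomorphic to a cubic hypersurface in $\mathbf P^4$}, J. Algebraic Geom. \textbf{5} (1996), 537--569.

\bibitem{OS20} J.~C.~Ottem and S.~Schreieder, \emph{On deformations of quintic and septic hypersurfaces}, J. Math. Pures Appl. \textbf{135} (2020), 140--158.

\bibitem{Si89} Y.-T.~Siu, \emph{Nondeformability of the complex projective space}, J. Reine Angew. Math. \textbf{399} (1989), 208--219; errata, \textbf{431} (1992), 65--74.

\bibitem{Wa83} J.~Wahl, \emph{A cohomological characterization of $\mathbb P^n$}, Invent. Math. \textbf{72} (1983), 315--322.

\end{thebibliography}

\end{document}
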